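\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cont}{cont}

\begin{document}

\title[Cubic forms in four variables]{Cubic forms in four variables and\\ twisted Mordell-Schinzel surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
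We prove strong approximation for the real quadratic twists of Mordell's surfaces $xyz=ax^3+by^3+c$. This gives a local criterion for a cubic form in 4 or more variables, with a rational zero, to represent a given integer. As a consequence, a positive proportion of all quaternary cubic forms represent every integer.
\end{abstract}

\maketitle

Which integers are values of a given cubic form? For nonsingular forms in at least 10 variables, congruences decide the answer \cite{BHB}. In 4 variables the known answers concern special forms, and rest on explicit polynomial identities. The best known is Demjanenko's theorem that every $n\not\equiv\pm4 \pmod 9$ is a sum of 4 cubes \cite{Dem}.

We obtain a general theorem in 4 variables from a variant of the equation $xyz=G(x,y)$, which was studied by Mordell \cite{Mor52}, Schinzel \cite{Sch} and Koll\'ar and Li \cite{KL}. Their equation always has the trivial solutions with $x,y=\pm1$, and the problem is to find infinitely many others. We replace $xy$ by an irreducible, indefinite quadratic form. In general there is then no solution to start from, but it turns out that solutions exist in every residue class that the congruences allow.

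\begin{notation}\label{not.f}
Let $f\in\Z[x_1,\dots,x_k]$ be a nonsingular cubic form and $X:=(f=0)\subset\PP^{k-1}$. For a zero $r\neq0$ of $f$ write
$$
f(x+tr)=f(x)+t\,q_r(x)+t^2\ell_r(x).
$$
The tangent hyperplane at $r$ is the linear subspace $T_r:=(\ell_r=0)\subset\Aff^k$. It contains $r$, and
$$
f(x+tr)=f(x)+t\,q_r(x),\quad q_r(x+tr)=q_r(x)\qquad\mbox{for } x\in T_r.
\eqno{(\ref{not.f}.1)}
$$
Thus $q_r$ gives a quadratic form on $T_r/\langle r\rangle$, the second fundamental form of $X$. A real zero $r$ is a {\it saddle point} if $q_r$ takes both signs on $T_r(\R)$.

Rational zeros are scaled to be primitive integer vectors. We set $T_r(\Z):=T_r\cap\Z^k$ and $T_r(\Z_p):=T_r\cap\Z_p^k$, and let $\cont(r)$ denote the greatest common divisor of the values of $q_r$ on $T_r(\Z)$. If $p\nmid\cont(r)$, then $f$ takes every value in $\Z_p$ on $T_r(\Z_p)$, by (\ref{not.f}.1).
\end{notation}

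\begin{thm}\label{main.thm}
Let $f$ be a nonsingular integral cubic form in $k\geq4$ variables with a rational saddle point $r$, and let $n\neq0$ be an integer. Assume that $f(x)=n$ has a solution in $T_r(\Z_p)$ for every prime $p\mid\cont(r)$. Then it has integer solutions, and they are Zariski dense in the hypersurface $(f=n)\subset\Aff^k$.

In particular, if $\cont(r)=1$ then $f$ represents every integer.
\end{thm}

\begin{cor}\label{prop.cor}
Fix $k\geq4$ and order the integral cubic forms in $k$ variables by the maximum of the absolute values of their coefficients. Then the forms that represent every integer have positive lower density.
\end{cor}

Both results come from the following surfaces.

\begin{notation}\label{not.S}
Let $q(x,y)$ be an integral quadratic form whose discriminant is positive and not a square, and let $G\in\Z[x,y]$. Consider the equation
$$
z\,q(x,y)=G(x,y).
\eqno{(\ref{not.S}.1)}
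$$
The splitting field of $q$ is a real quadratic field $L=\Q(\sqrt d)$, with $d$ squarefree. We write $\OO$ for its ring of integers, a bar for conjugation, and $N,\Tr$ for the norm and the trace.

The form $q$ is a rational multiple of $u\bar u$, where $u=x+\alpha y$ and $\alpha\in L$. Expand $G$ in $u,\bar u$ and move the mixed terms to the left. We see that (\ref{not.S}.1) is isomorphic over $\Q$ to
$$
S_A:=\bigl(z\,u\bar u=A(u)+\bar A(\bar u)-c\bigr),
\eqno{(\ref{not.S}.2)}
$$
where $A\in L[t]$ and $c=A(0)\in\Q$. Over $L$ this is the surface $S_{A,B}$ of \cite{KL}, with $B$ the conjugate of $A$. We assume that $c\neq0$, and that $A$ is nonconstant and has no multiple roots. Then $S_A$ is smooth and geometrically irreducible.

An affine variety satisfies {\it strong approximation} if its rational points are dense in its points over the finite ad\`eles. This does not depend on the choice of coordinates. For (\ref{not.S}.1) it implies that the integer solutions are dense in the product of the sets of $\Z_p$-solutions. So, if there is a solution in every $\Z_p$, then the integer solutions are Zariski dense.
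\end{notation}

\begin{thm}\label{sa.thm}
Assume that $A$ has a root $\theta$ such that $L(\theta)$ contains no abelian extension of $L$ other than $L$. Then $S_A$ satisfies strong approximation.
\end{thm}

The assumption holds if $A$ has a root in $L$, or if $\deg A\geq3$ and the Galois group of $A$ is the symmetric group. It also holds for all twists of Mordell's surfaces, which gives the following.

\begin{cor}\label{nodal.cor}
Let $g$ be an integral ternary cubic form such that the curve $(g=0)$ is geometrically irreducible, with a node whose tangents are real but not rational. Then $(g=n)\subset\Aff^3$ satisfies strong approximation for every $n\neq0$.
\end{cor}

Proof. The node is a rational point, so $g=n$ can be brought to the form (\ref{not.S}.1), with $G-n$ a binary cubic form. Thus $A(t)=\gamma t^3+n$, and $\gamma\neq0$ since $g$ is irreducible. Either $A$ has a root in $L$, or $L(\theta)/L$ is a pure cubic extension. The latter is not Galois since $L$ is real. So Theorem~\ref{sa.thm} applies. \qed

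\begin{say}[Plan of the proof]\label{plan.say}
For $k=4$, the restriction of $f$ to a tangent plane is a singular ternary form. After moving $r$ slightly, it satisfies the assumptions of Corollary~\ref{nodal.cor}. Larger values of $k$ reduce to $k=4$. So the main point is Theorem~\ref{sa.thm}.

We need to find $u\in L$, in a given residue class, such that $z$ is integral. Every prime that divides $\bar u$ imposes the condition that $u$ be congruent to a root of $A$. The difficulty is that we need new prime factors to move $u$ into the given class, and each of them brings a new condition.

We use $s$ auxiliary primes, raised to high powers, and one large prime, raised to the first power. The large prime puts $u$ in the right residue class. The exponents of the auxiliary primes then take care of the condition at the large prime. This uses a weak form of Artin's conjecture on primitive roots (Lemma~\ref{artin.lem}), and works only up to a quadratic symbol. The symbol is controlled by a reciprocity law and the sign of $u$ (Paragraph~\ref{rec.say}).

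We are left with congruences modulo very high powers of the auxiliary primes. These are solved by multiplying $u$ by a unit of $L$, which creates no further prime factors.
\end{say}

\begin{exmp}\label{small.exmp}
The form $q=2x^2-5y^2$ never takes the values $\pm1$, as we see modulo 5. Its values have no common factor, so $z(2x^2-5y^2)+x^3=n$ is solvable in every $\Z_p$. By Corollary~\ref{nodal.cor}, it is solvable in integers for every $n$.
\end{exmp}

\begin{rem}\label{hyp.rem}
Theorem~\ref{sa.thm} fails if $q$ is split or definite. For $xyz=x+y+1$, every integer solution has $z=0$ or $\min\{|x|,|y|\}\leq2$. For $z(x^2+y^2)=y-1$, only finitely many integer solutions have $z\neq0$. In both cases the solutions lie on finitely many curves.

Some assumption on $\theta$ is also needed. If $A$ is irreducible and $L(\theta)/L$ is cyclic of odd degree $>1$ then, apart from a fixed finite set, the primes dividing $\bar u$ split in $L(\theta)$. Artin reciprocity then restricts the residue class of $u$.
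\end{rem}

\begin{say}[Good primes]\label{good.say}
Let $\theta$ be as in Theorem~\ref{sa.thm}, and let $L^{\rm ab}$ be the maximal abelian extension of $L$. We claim that there is a $\lambda\in L^*$ such that
$$
E:=L\bigl(\theta,\sqrt{\lambda\theta}\bigr)\quad\mbox{satisfies}\quad E\cap L^{\rm ab}=L.
\eqno{(\ref{good.say}.1)}
$$
Set $F:=L(\sqrt\theta)\cap L^{\rm ab}$. If $F=L$, take $\lambda=1$. Otherwise $1<[F:L]=[F(\theta):L(\theta)]\leq2$. So $F=L(\sqrt\lambda)$ for some $\lambda\in L^*$, and $F(\theta)=L(\sqrt\theta)$. Then $\lambda\theta$ is a square in $L(\theta)$, hence $E=L(\theta)$.

Let $\Sigma$ be a finite set of primes that contains 2 and the primes ramified in $E/\Q$. We also assume that, outside $\Sigma$, the coefficients of $A$ are integral and $\theta,\lambda$ are units.

A prime $\fp$ of $L$ over $p\notin\Sigma$ is {\it good} if some prime of $E$ over $\fp$ has residue field $\F_p$. Then $p=\fp\bar\fp$ splits, and $E$ embeds over $L$ in $L_\fp=\Q_p$. So $A$ has a root $\theta_\fp\in\OO_\fp^*$ such that $\lambda\theta_\fp$ is a square. We fix one.

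For $u\in L^*$ set
$$
z(u):=\frac{A(u)+\bar A(\bar u)-c}{u\bar u}\in\Q.
$$
Let $p\notin\Sigma$. If $u$ is a unit at the primes over $p$, then $z(u)\in\Z_p$. If $\fp$ is good, $v_\fp(u)=0$ and $v_{\bar\fp}(u)=m\geq0$, then
$$
u\equiv\theta_\fp\pmod{\fp^m}\quad\Rightarrow\quad z(u)\in\Z_p.
\eqno{(\ref{good.say}.2)}
$$
Indeed, $v_\fp(u\bar u)=m$, and both $A(u)$ and $\bar A(\bar u)-c$ are divisible by $\fp^m$.

Next let $M$ be a positive integer that is divisible by 4 and by the primes in $\Sigma$. Let $P_M\subset L^*$ be the group of totally positive elements that are $\equiv1\pmod M$. The ray class group $C_M$ is the group of fractional ideals prime to $M$, modulo those generated by elements of $P_M$. The norm of ideals gives a homomorphism $C_M\to(\Z/M)^*$.

Let $H/L$ be the ray class field, $\tilde E$ the Galois closure of $E/\Q$, and $K:=\tilde EH$. Then $K/\Q$ is Galois, and ramified only at divisors of $M$. By (\ref{good.say}.1), every $\fc\in C_M=\Gal(H/L)$ is the restriction of some
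$$
\sigma\in\Gal(K/E).
\eqno{(\ref{good.say}.3)}
$$
If $\sigma$ is the Frobenius element over $\Q$ of a prime of $K$ not dividing $M$, then the prime of $L$ below it is good and lies in $\fc$. So, by Chebotarev's theorem, every class contains infinitely many good primes.
\end{say}

The next lemma follows the method of Gupta and Murty \cite{GM}. It is important that $s$ does not depend on $M$.

\begin{lem}\label{artin.lem}
Set $D:=[\tilde E:\Q]$ and $s:=3(D+1)$. Let $M$ be as above, and $\fc\in C_M$ a class whose norm is $-1$ modulo $M$. Let $\eta_1,\dots,\eta_s\in\OO$ be multiplicatively independent. Then there are infinitely many good primes $\fp\in\fc$ such that the $\eta_i$ generate a subgroup of index $\leq2$ in $(\OO/\fp)^*$.
\end{lem}

Proof. We use the following theorem of Murty and Murty \cite{MM}. Let $\mathcal C$ be a conjugacy class of $\Gamma=\Gal(K/\Q)$ that meets an abelian subgroup of index $\leq D$. Let $\pi_{\mathcal C}(x;m)$ be the number of primes $p\leq x$ with Frobenius class $\mathcal C$ and $p\equiv1\pmod m$. Then, for every $\vartheta<1/\max\{D-2,2\}$ and every $B$,
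$$
\sum_{m\leq x^\vartheta}\Bigl|\pi_{\mathcal C}(x;m)-\frac{|\mathcal C|}{|\Gamma|}\frac{\operatorname{li}(x)}{\varphi(m)}\Bigr|\ll\frac{x}{(\log x)^B},
\eqno{(\ref{artin.lem}.1)}
$$
where $m$ runs through the integers prime to the discriminant of $K$.

Let $\mathcal C$ be the class of $\sigma$ in (\ref{good.say}.3). The group $\Gal(K/L)$ embeds in $\Gal(\tilde E/L)\times C_M$, so $\Gal(K/\tilde E)$ is central in it. Hence $\sigma$ and $\Gal(K/\tilde E)$ generate an abelian group of index $\leq D$ in $\Gamma$. Thus (\ref{artin.lem}.1) holds with $\vartheta=3/s$.

Sift the numbers $p-1$, where $p\leq x$ has Frobenius class $\mathcal C$, by the primes below $x^{1/s}$ that do not divide $M$. The level of distribution is the cube of the sifting limit, and the lower bound of the linear sieve is positive for every exponent above 2; see \cite[Chap.12]{FI}. So $\gg x/(\log x)^2$ primes $p$ survive. Each is the norm of a good prime $\fp\in\fc$, hence $p\equiv-1\pmod M$. Since $4\mid M$, we conclude that $(p-1)/2$ is odd and has no prime factor below $x^{1/s}$.

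Discard the finitely many $\fp$ that divide some $\eta_i$. If the index for $\fp$ is $>2$, then it is $\geq x^{1/s}$. So the subgroup has at most $Y:=x^{1-1/s}$ elements. Set $T:=\lfloor Y^{1/s}\rfloor$. Two of the products $\prod\eta_i^{a_i}$ with $0\leq a_i\leq T$ are congruent modulo $\fp$. Cancelling common factors, we get that $\fp$ divides
$$
\prod_{b_i>0}\eta_i^{b_i}-\prod_{b_i<0}\eta_i^{-b_i}\qquad\mbox{for some } b\neq0 \mbox{ with } |b_i|\leq T.
$$
These are $O(T^s)$ nonzero elements of $\OO$. Each has norm $\exp O(T)$, hence $O(T)$ prime factors. So there are only $O(T^{s+1})=O(x^{1-1/s^2})$ such primes $\fp$. \qed

\begin{say}[A reciprocity law]\label{rec.say}
For a place $v$ of $\Q$ and $w\in(L\otimes\Q_v)^*$ with $\Tr w\neq0$, consider the Hilbert symbol
$$
\beta_v(w):=\bigl(\Tr w,\,-d\,Nw\bigr)_v\in\{1,-1\}.
$$
It is locally constant in $w$. For $w\in L^*$ with $\Tr w\neq0$ we have $\prod_v\beta_v(w)=1$ by Hilbert reciprocity. We need 3 local computations, where $p\nmid2d$.

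\smallskip
(\ref{rec.say}.1) $\beta_\infty(w)=-1$ iff $w$ is totally negative. This holds since $d>0$.

\smallskip
(\ref{rec.say}.2) If $w$ is a unit at the primes over $p$, then $\beta_p(w)=1$. This is clear if $\Tr w$ is a unit. Otherwise $w=a+b\sqrt d$ with $p\mid a$, and $-d\,Nw\equiv(db)^2\pmod p$ is a square in $\Z_p^*$.

\smallskip
(\ref{rec.say}.3) If $p=\fp\bar\fp$ splits, $v_\fp(w)=0$ and $v_{\bar\fp}(w)=1$, then $\beta_p(w)=1$ iff $w$ is a square modulo $\fp$. Indeed, $v_p(-d\,Nw)=1$ and $\Tr w\equiv w\pmod\fp$.
\end{say}

\begin{say}[Proof of Theorem~\ref{sa.thm}]\label{sa.pf}
We are given a finite set of primes $\Sigma$, and a nonempty open subset of $S_A(\Q_p)$ for each $p\in\Sigma$. We may enlarge $\Sigma$, so we assume that it is as in Paragraph~\ref{good.say}. We need a rational point that lies in these open sets and is integral outside $\Sigma$.

Since $S_A$ is smooth, each open set contains a point $(u_p,z_p)$ with $Nu_p\neq0$ and $\Tr(\lambda u_p)\neq0$. Choose $M$, divisible by 4, whose set of prime factors is $\Sigma$. We take $M$ so divisible that for all $u\in u_p\bigl(1+M(\OO\otimes\Z_p)\bigr)$, the point $(u,z(u))$ lies in the given open set, $\Tr(\lambda u)\neq0$, and $\beta_p(\lambda u)=\beta_p(\lambda u_p)$. Set
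$$
\nu:=\prod_{p\in\Sigma}\beta_p(\lambda u_p)\in\{1,-1\}.
$$
Call $u\in L^*$ {\it admissible} if it lies in these neighborhoods of the $u_p$, and $\nu\lambda u$ is totally positive. By weak approximation in $L$ there are admissible elements, and they form a coset of $P_M$. By (\ref{rec.say}.1), they satisfy
$$
\beta_\infty(\lambda u)\prod_{p\in\Sigma}\beta_p(\lambda u)=1.
\eqno{(\ref{sa.pf}.1)}
$$
Let $(u)'$ denote the part of the ideal $(u)$ that is prime to $\Sigma$. Its class $\fc_1\in C_M$ is the same for all admissible $u$. It remains to find an admissible $u$ such that $u$ and $z(u)$ are integral outside $\Sigma$.

\medskip
{\it Step 1: The auxiliary primes.} The class $\fc_0\in C_M$ of $(1+M\sqrt d)$ has norm $M^2d-1\equiv-1\pmod M$. Let $s$ be as in Lemma~\ref{artin.lem}. Choose good primes $\fp_1,\dots,\fp_s$, over distinct primes $p_1,\dots,p_s$, such that
$$
\bar\fp_1\in\fc_1\fc_0^{-1}.
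$$
Since $L$ is real, it has a totally positive unit $\epsilon\neq1$ with $\epsilon\equiv1\pmod{Mp_1\cdots p_s}$. Set
$$
e_i:=v_{\fp_i}(\epsilon-1),\qquad e:=\max_i e_i,\qquad M':=M(p_1\cdots p_s)^e.
$$
Ray class groups are finite, so some positive power of $\bar\fp_i$ has a totally positive generator
$$
\eta_i\equiv1\pmod{M(\fp_1\cdots\fp_s)^e}.
$$
The $\eta_i$ lie in $\OO\cap P_M$ and are multiplicatively independent.

\medskip
{\it Step 2: The large prime.} The signs of an admissible $u$, and its valuations over $\Sigma$, are fixed. So there is a $\kappa\in\Q^*$ such that the ideal $(u)'\bar\fp_1^{-1}$ has norm $\kappa\,Nu$ for every admissible $u$. Here $v_{p_1}(\kappa)=-1$, and $v_{p_i}(\kappa)=0$ for $i>1$. In $\Q_{p_i}$, the norm $Nu$ is the product of the images of $u$ in $L_{\fp_i}$ and $L_{\bar\fp_i}$. By weak approximation there is thus an admissible $u_0$ such that
$$
u_0\equiv\theta_{\fp_i}\pmod{\fp_i^e}\quad\mbox{and}\quad\kappa\,Nu_0\equiv-1\pmod{p_i^e}\qquad\mbox{for every } i.
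$$
Then $\fa:=(u_0)'\bar\fp_1^{-1}$ is prime to $M'$. Its class in $C_M$ is $\fc_0$, so its norm is $-1$ modulo $M'$.

Apply Lemma~\ref{artin.lem} to $M'$, the class of $\bar\fa$, and the $\eta_i$. We get a good prime $\fp_0$, of norm $p_0\equiv-1\pmod{M'}$, such that the $\eta_i$ generate a subgroup of $(\OO/\fp_0)^*$ that contains all squares. Also $\bar\fp_0=\xi\fa$ for some $\xi\in P_{M'}$. So $u_1:=\xi u_0$ is admissible, and
$$
(u_1)'=\bar\fp_0\bar\fp_1,\qquad u_1\equiv\theta_{\fp_i}\pmod{\fp_i^e}\quad\mbox{for } 1\leq i\leq s.
$$

\medskip
{\it Step 3: The condition at $\fp_0$.} Apply Hilbert reciprocity to $\lambda u_1$. The places in $\Sigma\cup\{\infty\}$ together contribute 1 by (\ref{sa.pf}.1). The prime $p_1$ contributes 1 by (\ref{rec.say}.3), since $\lambda\theta_{\fp_1}$ is a square. Every other prime $p\neq p_0$ contributes 1 by (\ref{rec.say}.2). Hence $\beta_{p_0}(\lambda u_1)=1$, and so $\lambda u_1$ is a square modulo $\fp_0$.

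Since $\lambda\theta_{\fp_0}$ is also a square, so is $\theta_{\fp_0}/u_1$. Thus there are $k_i\geq0$ such that
$$
u_2:=u_1\eta_1^{k_1}\cdots\eta_s^{k_s}\equiv\theta_{\fp_0}\pmod{\fp_0}.
$$
This $u_2$ is admissible, $u_2\equiv\theta_{\fp_i}\pmod{\fp_i^e}$ for $1\leq i\leq s$, and
$$
(u_2)'=\bar\fp_0\,\bar\fp_1^{m_1}\cdots\bar\fp_s^{m_s}\qquad\mbox{for some } m_i\geq0.
$$

\medskip
{\it Step 4: The conditions at $\fp_1,\dots,\fp_s$.} Set $\epsilon_1:=\epsilon^{p_0-1}$. Each $p_i$ is odd, and does not divide $p_0-1$ since $p_0\equiv-1\pmod{p_i}$. So $\epsilon_1$ is a topological generator of the pro-$p_i$ group $1+\fp_i^{e_i}\OO_{\fp_i}$. This group contains $\theta_{\fp_i}/u_2$. Therefore
$$
u_2\epsilon_1^j\equiv\theta_{\fp_i}\pmod{\fp_i^{m_i}}
$$
holds for all $j$ in some residue class modulo a power of $p_i$. The $p_i$ are distinct, so one $j$ works for all $i$.

Set $u:=u_2\epsilon_1^j$. It is admissible, $(u)'=(u_2)'$, and $u\equiv u_2\pmod{\fp_0}$. Thus $u$ is integral outside $\Sigma$, and so is $z(u)$ by (\ref{good.say}.2). \qed
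\end{say}

\begin{say}[Tangent planes of cubic surfaces]\label{tan.say}
Assume that $k=4$, and let $h$ be the Hessian determinant of $f$. For $r\in X$, the matrix of $q_r$ is half of the Hessian matrix at $r$. The vector $r$ is isotropic for $q_r$, with orthogonal complement $T_r$. So $h(r)$ is, up to a nonzero square, the discriminant of $q_r$ on $T_r/\langle r\rangle$. In particular, a real $r$ is a saddle point iff $h(r)>0$.

If $r$ lies on none of the 27 lines, then $f|_{T_r}$ is geometrically irreducible. If, in addition, $r$ is rational and $h(r)$ is positive and not a square, then Corollary~\ref{nodal.cor} applies to $f$ on the lattice $T_r(\Z)$.

Finally, for $n\neq0$, the solvability of $f=n$ in $T_r(\Z_p)$ is an open condition on $r\in X(\Q_p)$. Indeed, let $x$ be a solution. If $r'$ is close to $r$, then $T_{r'}$ contains an $x'$ close to $x$. Then $n/f(x')$ is the cube of a unit, and we can rescale $x'$.
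\end{say}

\begin{lem}\label{large.lem}
Let $k=4$ and let $p\geq11$ be a prime such that $p\nmid n$ and $f$ is nonsingular modulo $p$. Then $f=n$ has a solution in $T_r(\Z_p)$ for every $r\in X(\Q)$.
\end{lem}

Proof. In a basis of $T_r(\Z)$ that includes $r$, we have $f=z\,q(x,y)+g(x,y)$. We are done unless $q\equiv0\pmod p$. In that case $g$ modulo $p$ defines a plane section of a smooth cubic surface, so it has no multiple factors. Thus $g(x,y)=nw^3$ is a smooth plane cubic over $\F_p$. It has at least $p+1-2\sqrt p>3$ points, hence one with $w\neq0$. This lifts to $\Z_p$ by Hensel's lemma. \qed

\begin{lem}\label{move.lem}
Let $k=4$, $r\in X(\Q)$, and let $\Omega\subset\prod_{v\in\Sigma}X(\Q_v)$ be a neighborhood of $r$, where $\Sigma$ is a finite set of places. Then the points $r'\in X(\Q)\cap\Omega$ for which $h(r')$ is not a square are Zariski dense in $X$.
\end{lem}

Proof. First we find a point $w\in X(\C)$ where $h|_X$ has a simple zero. The planes through a line of $X$ give residual conics, and these define a double cover of $\PP^1$ by the line. The zeros of $h$ on the line are the 2 ramification points. Since $X\cap(h=0)$ is infinite, it contains a point $w$ that lies on no line.

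The tangent plane section at $w$ is then a cuspidal cubic. So $X$ is locally the graph of a function $\rho(y_1,y_2)$ with quadratic part $y_1^2$, in which the coefficient of $y_2^3$ is nonzero. Up to a unit, $h|_X$ equals $\rho_{12}^2-\rho_{11}\rho_{22}$, where the subscripts denote derivatives. Its derivative in $y_2$ is nonzero at $w$, as needed.

A smooth cubic surface with a rational point is unirational over $\Q$ \cite{Kol}. Let $\phi:\Aff^m\dashrightarrow X$ be a dominant map defined over $\Q$. There is a dense open $X^\circ\subset X$, all of whose complex points are images of points where $\phi$ is smooth.

For $a,b\in X$, let $\tau_b(a)=\tau_a(b)$ be the third point of $X$ on the line through $a$ and $b$. Each $\tau_b$ is a birational involution. It is a local isomorphism at $a$ if the line meets $X$ in 3 distinct points.

The points $b=\tau_r(\phi(t_0))$, for $t_0\in\Q^m$, are Zariski dense in $X$. Choose one such that the lines joining $b$ to $r$ and to $w$ each meet $X$ in 3 distinct points, and $\tau_w(b)\in X^\circ$. Then $\psi:=\tau_b\circ\phi$ is dominant, defined over $\Q$, and $\psi(t_0)=r$. Moreover, $\psi$ is smooth at some point that maps to $w$.

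Let $x_i$ be a coordinate that is nonzero at $w$. The pull-back of $h/x_i^4$ by $\psi$ has a simple zero, so it is not a square in $\C(t)$. The $t\in\Q^m$ where its value is a square thus form a thin set. So do the $t$ that map into any given curve of $X$. The complement of a thin set is dense in $\prod_{v\in\Sigma}\Q_v^m$ \cite[Sec.3.5]{Ser}. We can thus take $r'=\psi(t)$ for suitable $t$ near $t_0$. \qed

\begin{say}[End of the proof of Theorem~\ref{main.thm}]\label{main.pf}
The assumption says that $f=n$ is solvable in $T_r(\Z_p)$ for every $p$.

Let $k=4$. Let $\Sigma$ consist of $\infty$ and the finitely many primes excluded in Lemma~\ref{large.lem}. By Paragraph~\ref{tan.say} and Lemma~\ref{large.lem}, every $r'\in X(\Q)$ that is close enough to $r$ at the places in $\Sigma$ is a saddle point, and $f=n$ is solvable in $T_{r'}(\Z_p)$ for every $p$. By Lemma~\ref{move.lem}, infinitely many of these $r'$ lie on no line and have $h(r')$ not a square.

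For each of them, the integral points are Zariski dense in the surface $(f=n)\cap T_{r'}$ by Corollary~\ref{nodal.cor}. These surfaces are distinct, since an irreducible plane cubic has only one singular point. So their union is Zariski dense in the irreducible threefold $(f=n)$.

Now let $k\geq5$. Consider subspaces $V=\langle r,v_1,v_2,v_3\rangle$, where $v_3\in\Z^k$ is arbitrary and $v_1,v_2\in T_r(\Z)$ satisfy the following.

\smallskip
(\ref{main.pf}.1) $q_r(v_1)>0$, and $n/f(v_1)$ is the cube of a unit of $\Z_p$ for every $p\mid\cont(r)$.

\smallskip
(\ref{main.pf}.2) $q_r(v_2)<0$, and every common prime factor of $q_r(v_1)$ and $q_r(v_2)$ divides $\cont(r)$.

\smallskip
The first condition holds for all $v_1$ in some open cone and residue class; take $v_1$ close to the given $p$-adic solutions. Given $v_1$, the second also holds for all $v_2$ in some open cone and residue class. So these $V$ are Zariski dense in the Grassmannian of 4-dimensional subspaces that contain $r$.

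By Bertini's theorem, $f|_V$ is nonsingular for general $V$. By (\ref{main.pf}.1--2), $f$ on the lattice $V\cap\Z^k$ then satisfies the assumptions of the theorem. Thus the integral points are Zariski dense in $(f=n)\cap V$. The variety of pairs $(V,x)$ with $x\in V$ and $f(x)=n$ is irreducible and maps onto $(f=n)$. So the union of these threefolds is Zariski dense in $(f=n)$. \qed
\end{say}

\begin{exmp}[Sums of 4 cubes]\label{cubes.exmp}
For $f=x_1^3+x_2^3+x_3^3+x_4^3$ the surface $X$ is rational over $\Q$, so it satisfies weak approximation. By Paragraph~\ref{tan.say} and Lemma~\ref{large.lem}, we may therefore check the local conditions using a different tangent plane at each place.

The point $(1,-1,1,-1)$ is a saddle point. Its tangent plane contains the vectors $(t+1,t-1,-t,-t)$, where $f=6t$. This settles the primes $p\geq5$, and also $p=2,3$ when $p\mid n$. On the tangent plane at $(1,-1,0,0)$ we have $f=x_3^3+x_4^3$. This takes all odd values in $\Z_2$, and all values $\equiv\pm1,\pm2\pmod9$ in $\Z_3$.

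So we get a new proof of Demjanenko's theorem, in a stronger form: for every nonzero $n\not\equiv\pm4\pmod9$, the representations of $n$ as a sum of 4 cubes are Zariski dense.

For $n\equiv\pm4\pmod9$ the local condition fails for every $r$. In any solution the $x_i$ are congruent to each other modulo 3, and nonzero. So $x\in T_r$ implies that $\sum r_i^2\equiv0\pmod3$. Then exactly 3 of the $r_i$ are prime to 3, which makes $\sum r_i^3\equiv0\pmod 9$ impossible.
\end{exmp}

\begin{say}[Proof of Corollary~\ref{prop.cor}]\label{prop.pf}
We can set the extra variables to 0, so assume that $k=4$. Write
$$
f=g(y)+x_4Q(y)+x_4^2\,l(y)+ax_4^3,\qquad y=(x_1,x_2,x_3),
$$
with all coefficients at most $H$ in absolute value. By \cite{Bha}, the ternary cubic forms $g$ with a nontrivial rational zero have lower density $\delta>0$. For each such $g$ fix a primitive zero $\rho\in\Z^3$, and set $r:=(\rho,0)$. Then
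$$
\begin{array}{rcl}
\ell_r(y,x_4)&=&y\cdot\nabla g(\rho)+x_4\,Q(\rho),\\[.5ex]
q_r(y,x_4)&=&\rho\cdot\nabla g(y)+x_4\,\rho\cdot\nabla Q(y)+x_4^2\,l(\rho).
\end{array}
\eqno{(\ref{prop.pf}.1)}
$$
Singular forms have density 0. By Theorem~\ref{main.thm}, it is enough to show that $r$ is a saddle point with $\cont(r)=1$ for a set of $f$ of positive lower density.

\medskip
{\it Large primes.} Let $Z\subset\Aff^{20}_\Z$ be the closed set of cubic forms whose restriction to some plane vanishes to order $\geq3$ at some point with $x_4=0$. The point and the plane depend on 4 parameters, and impose 6 independent linear conditions. So $Z$ has codimension $\geq2$ in every characteristic. If $p\mid\cont(r)$, then $f\bmod p$ lies in $Z(\F_p)$ by (\ref{not.f}.1).

By Ekedahl's sieve \cite{Eke}, which applies to closed sets of codimension $\geq2$, the upper density of the $f$ that lie in $Z$ modulo some $p>P_1$ tends to 0 as $P_1\to\infty$.

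Let $b_p(g)$ be the proportion of the triples $(Q,l,a)$ modulo $p$ for which $f\in Z(\F_p)$. Its mean value over $g$ is $O(p^{-2})$. So we can fix $P_0$ such that, for every $P_1$,
$$
\sum_{P_0<p\leq P_1}b_p(g)\leq\tfrac12
\eqno{(\ref{prop.pf}.2)}
$$
holds outside a set of $g$ of density $\leq\delta/4$.

\medskip
{\it Small primes.} Discard a further set of $g$ of density $\leq\delta/4$. We may then assume that $g/H$ lies in a fixed compact set of nonsingular real forms, and that $g$ lies in a fixed compact set of nonsingular forms over $\Z_p$ for each $p\leq P_0$. The $g$ with a rational flex form a thin set, so they have density 0 \cite[Sec.3.4]{Ser}. Discard these too. The remaining $g$ with a rational zero have lower density $\geq\delta/2$.

By compactness there is an $e$, independent of $g$, such that $\nabla g(\rho)\not\equiv0\pmod{p^e}$ for $p\leq P_0$. We require that
$$
Q\equiv0\pmod{p^e}\quad\mbox{and}\quad l(\rho)\not\equiv0\pmod p\qquad\mbox{for } p\leq P_0.
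\eqno{(\ref{prop.pf}.3)}
$$
Then $T_r(\Z_p)$ contains a vector $(y,1)$ with $y\equiv0\pmod p$. By (\ref{prop.pf}.1), the value of $q_r$ on it is a unit. So $p\nmid\cont(r)$.

\medskip
{\it The real place.} Since $\rho$ is not a flex, $q_r$ is nonzero on some real vector $(y,0)\in T_r$. Let $\varepsilon=\pm1$ be the sign of this value; it depends only on $g$ and $\rho$. Set $\hat\rho:=\rho/|\rho|$. By compactness, $|\nabla g(\hat\rho)|\gg H$. We require that
$$
\mbox{the coefficients of $Q$ lie in $[-\mu H,\mu H]$}\quad\mbox{and}\quad\varepsilon\,l(\hat\rho)\leq-H/2,
\eqno{(\ref{prop.pf}.4)}
$$
for a small constant $\mu>0$. Then $T_r(\R)$ contains a vector $(y,1)$ with $|y|\ll\mu$. The value of $q_r/|\rho|$ on it is $l(\hat\rho)+O(\mu^2H)$, which has sign $-\varepsilon$ if $\mu$ is small enough. So $r$ is a saddle point.

\medskip
{\it Counting.} For each remaining $g$, (\ref{prop.pf}.4) defines a convex set of triples $(Q,l,a)$ of volume $\gg H^{10}$. The conditions (\ref{prop.pf}.3) select a fixed positive proportion of the residue classes. By (\ref{prop.pf}.2), at least half of the residue classes modulo $\prod_{P_0<p\leq P_1}p$ avoid $Z$ at all these primes. The two moduli are coprime, and for fixed $P_1$ the error in counting lattice points is $O(H^9)$, uniformly in $g$.

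So the $f$ for which $r$ is a saddle point, and $\cont(r)$ has no prime factor $\leq P_1$, have lower density at least some $\delta'>0$ that is independent of $P_1$. Finally, choose $P_1$ so large that the primes above $P_1$ exclude a set of upper density $<\delta'$. \qed
\end{say}

\begin{say}[The geometry of the surfaces $S_A$]\label{geom.say}
The open set $(u\bar u\neq0)\subset S_A$ is the torus whose group of rational points is $L^*$. Its complement consists of $2\deg A$ lines, one for each root of $A$ and of $\bar A$. The form $du\wedge d\bar u/(u\bar u)$ extends across these lines without zeros, so $S_A$ is a log Calabi-Yau surface.

The units of $L$ act on the torus, but not on $S_A$. In Step 4 of Paragraph~\ref{sa.pf}, a unit moves a point that may be $p_i$-adically close to infinity to a point close to one of the lines. This takes over the role that the automorphisms of \cite{KV} play in \cite{KL}.

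For $A=\gamma t^3+n$, the element $-n\gamma\theta$ is a square in $L(\theta)$, and the symbols $\beta_v(-n\gamma u)$ are the local invariants of a Brauer class on $S_A$. This class takes both values on $S_A(\R)$, so it does not obstruct strong approximation. It does mean that the signs of $u$ cannot be prescribed as well.
\end{say}

\begin{say}[Comments on earlier work]\label{comments.say}
The methods of \cite{Mor52, Sch, KL} transform known solutions into new ones. In \cite{KL} this also yields solutions with $z$ divisible by a given number, provided that one large enough solution of this kind is known. See \cite{Gre} for further uses of this idea. Theorem~\ref{sa.thm} needs no initial solution.

The surfaces $S_A$ with $\deg A=1$ appear in the work of Harpaz \cite{Harpaz} on log K3 surfaces. He gave an example with Zariski dense integral points, proved that density fails over $\Z$ for the split forms, and showed that the Brauer-Manin obstruction does not explain all failures of the integral Hasse principle on log K3 surfaces. We know of no earlier proof of strong approximation over $\Z$ for any of the $S_A$.

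Making up for a small unit rank with auxiliary primes, so that the method of \cite{GM} applies, is an idea from the study of Euclidean rings; see \cite{Harper}. Moving rational points of cubic surfaces by chord constructions, as in Lemma~\ref{move.lem}, is in the spirit of \cite{SD}.

The identity (\ref{not.f}.1) is classical. It lies behind the linear identities for sums of cubes in \cite{Mor69}, and rational zeros of the cubic part were used by Watson \cite{Wat} for cubic equations in many variables. If $q_r$ takes the value $\pm1$ on $T_r(\Z)$, then (\ref{not.f}.1) shows at once that $f$ represents every integer. For $k\geq5$, the theory of indefinite quadratic forms gives good control of the values of $q_r$, so the existence of solutions is much easier there. For $k=4$ the form $q_r$ is binary, and its values are governed by a class group about which we know nothing. Theorem~\ref{sa.thm} gets around this.
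\end{say}

\begin{say}[Open cases]\label{open.say}
Our method does not settle the Mordell-Schinzel conjecture of \cite{KL}. For the equation $xyz=G(x,y)$, the field $L$ is replaced by $\Q\times\Q$, which has only finitely many units. So Step 4 of Paragraph~\ref{sa.pf} has no analog, and Remark~\ref{hyp.rem} shows that a proof would have to use the degree of $G$.

The local condition in Theorem~\ref{main.thm} is also stronger than solvability in $\Z_p^k$. By Example~\ref{cubes.exmp}, whether it can be weakened to the latter includes the question whether every $n\equiv\pm4\pmod9$ is a sum of 4 cubes.
\end{say}

\end{document}
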